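\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Singularities of Curve Shortening Flow: the figure-eight case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Grayson's conjecture that a figure-eight whose lobes have equal area shrinks to a point under curve
shortening flow. It follows from a general result (Theorem A): at its first singular time, a closed plane curve
with finitely many self-intersections cannot collapse onto a doubly traced arc.

We then find the shape of the collapse (Theorem B). Every such figure-eight, rescaled to fill a square, converges
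to a bowtie. No symmetry or convexity is assumed. We also prove that vanishing $n$-loops converge to the squeezed
bowtie, as conjectured by Angenent et al. The shape is obtained from the Lagrangian angle and the primitive of the
Liouville form, following Neves' work on zero-Maslov class flows.
\end{abstract}

\maketitle

\section{Introduction}

An embedded closed curve in the plane shrinks to a round point under curve shortening flow, by the theorems of
Gage and Hamilton \cite{GH} and Grayson \cite{Gr1}. Much less is known about curves that cross themselves.
Angenent \cite{An2} showed that they converge, at the first singular time, to a curve with finitely many singular
points. His description allows the limit to trace an arc more than once.

The simplest curve for which this matters is a figure-eight with lobes of equal area. Grayson \cite{Gr2} proved
that both areas tend to zero and that the isoperimetric ratio blows up. He conjectured that the curve shrinks to a
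point, and not to a slit. Drugan, He, and Warren \cite{DHW} confirmed this under symmetry and curvature assumptions.
Coiculescu and Schwartz \cite{CS} considered figure-eights with two axes of symmetry, convex lobes, and a
monotonicity condition on the curvature. They proved that these converge to a bowtie when their bounding box is
rescaled to a square. Angenent et al.\ \cite{An+} introduced $n$-loops, which generalize the figure-eight, and
conjectured on formal and numerical grounds that a vanishing $n$-loop converges to a squeezed bowtie. As far as we
know, these are the strongest earlier results on the two questions.

In this paper we answer both. Theorem A excludes doubly traced arcs for all closed curves with finitely many
self-intersections, and Grayson's conjecture is a special case. Theorem B gives the bowtie for every figure-eight
with equal lobes, and the squeezed bowtie for every vanishing $n$-loop.

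A figure-eight with equal lobes is an exact zero-Maslov class Lagrangian in $\C$. To study singularities of such
Lagrangians in $\C^n$, Neves \cite{Ne} inserted the Lagrangian angle in Huisken's monotonicity formula. He then
used the primitive of the Liouville form, a quantity of lower order, to carry information through regions where
the angle is not controlled. Both ideas drive the proof of Theorem B. For curves the primitive is a swept area,
and it has been used for other purposes in \cite{DHW,INS,ST}. The passage from growth estimates to homogeneous
limits follows the three-annulus method, used for Lagrangian flows in \cite{LSS}. The other main ingredient is a
unique continuation result for parabolic equations which needs no boundary conditions.

Section \ref{prelim} collects the known facts we use, and Section \ref{state} states and discusses the theorems.
Theorem A is proved in Section \ref{A}. Section \ref{tangent} identifies the tangent flow, Section \ref{evol}
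derives the equation for the primitive, and Section \ref{B} proves Theorem B. The unique continuation result is in
the appendix.

\section{Preliminaries}\label{prelim}

Let $(\gamma_t)_{0\leq t<T}$ be a maximal curve shortening flow of closed immersed curves in $\R^2$. Call a
function on the flow {\em caloric} if it solves $\partial_tf=\Delta f$, where $\Delta$ is the second derivative
in arclength. The coordinates $x,y$ are caloric, and so is the tangent angle $\theta$. The angle is single valued
when the rotation number is zero.

We use the following consequences of Angenent's Sturmian theory \cite{An1,An2}. The number of self-intersections
does not increase, and it drops at a tangency. For $t>0$, the angle $\theta$ and each nonzero linear function have
finitely many critical points. Their number does not increase, and it drops when one of them is degenerate.

A {\em figure-eight} is a closed curve of rotation number zero whose only self-intersection is a transverse double
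point. This property is preserved by the flow. If $\alpha\in(0,\pi)$ is the interior angle of the two lobes, each
lobe turns by $\pm(\pi+\alpha)$ and loses area at rate $\pi+\alpha$. The figure-eight is {\em balanced} if the two
areas are equal. Grayson \cite{Gr2} proved that the flow of a figure-eight is smooth until the area of a lobe tends
to zero. In the balanced case, therefore, both areas tend to zero as $t\to T$.

An {\em $n$-loop} is a closed curve which is symmetric about the $x$-axis, has $n-1$ self-intersections, and on
which $x$ has exactly two critical points. It is the union of the graphs of two functions $\pm u$, and its rotation
number is $0$ or $\pm1$. While it remains an $n$-loop, each of its $n$ regions loses area at a rate at most $2\pi$.

For $t$ close to $T$, the critical points of $x$ on $\gamma_t$ are nondegenerate and move continuously. They cut
$\gamma_t$ into graphs $y=u(x,t)$, which we call {\em branches}. Since $x$ is caloric, the interval on which a
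branch is defined shrinks strictly with time. Each branch solves
\begin{equation}\label{graph}
u_t=\frac{u_{xx}}{1+u_x^2}=(\arctan u_x)_x .
\end{equation}
A bound for a solution of \eqref{graph} on a parabolic cylinder bounds all its derivatives on a smaller cylinder
\cite{ES,EH}. The difference $w=u_1-u_2$ of two branches satisfies
\begin{equation}\label{diff}
\arctan u_{1,x}-\arctan u_{2,x}=aw_x,\qquad w_t=(aw_x)_x,
\end{equation}
where $a\in(0,1]$ is the mean of $(1+p^2)^{-1}$ over the slopes $p$ between $u_{1,x}$ and $u_{2,x}$. In the
variables $\xi=(x-x_0)/\sqrt{T-t}$ and $\tau=-\log(T-t)$, this reads
\begin{equation}\label{diff2}
w_\tau=aw_{\xi\xi}+(a_\xi-\xi/2)w_\xi .
\end{equation}

Let $\Phi_{z,t}$ be the backward heat kernel centered at $(z,t)$. If $f\geq0$ is a subsolution of the heat
equation on the flow, Huisken's formula \cite{Hu} shows that $\int_{\gamma_{t'}}f\,\Phi_{z,t}$ is nonincreasing in
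$t'<t$. In particular
\begin{equation}\label{mean}
f(p,t)\leq\int_{\gamma_{t'}}f\,\Phi_{\gamma_t(p),t}.
\end{equation}

Suppose that $\gamma_t$ shrinks to the origin, and set $M_\tau=\gamma_t/\sqrt{T-t}$. We recall the standard
consequences of the same formula \cite{Hu,Il}. The length ratios of $M_\tau$ are uniformly bounded. Every sequence
$\tau_i\to\infty$ has a subsequence along which the length measures of $M_{\tau_i+s}$ converge, locally uniformly
in $s$, to a nonzero measure independent of $s$. We call it a {\em tangent measure}. Its Gaussian mass does not
depend on the sequence. In any given unit interval of values of $s$ there are {\em good times} $\tau_i+s_i$ at which
the Gaussian $L^2$-norm of the normal velocity of $M_\tau$ tends to zero. At these times a subsequence of the curves
converges in $C^1_{loc}$ to a finite union of complete self-shrinkers. A complete self-shrinker is either a line
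through the origin or a bounded, strictly locally convex curve \cite{AL}.

Finally, $h_k(x,t)$ denotes the polynomial solution of $h_t=h_{xx}$ with $h_k(x,0)=x^k$. It is parabolically
homogeneous of degree $k$, it has $k$ simple real zeros when $t<0$, and $\partial_xh_k=kh_{k-1}$. A solution of the
heat equation on $\R\times(-\infty,0)$ with polynomial growth is a finite linear combination of the $h_k$.

\section{Statement of results}\label{state}

\begin{thma}
Suppose that $\gamma_0$ has finitely many self-intersections. Near each point outside a finite set, $\gamma_t$
consists, for $t$ close to $T$, of finitely many arcs which converge smoothly as $t\to T$. No two of the limit arcs
have a subarc in common.

If the area of the set of points with nonzero winding number tends to zero, then $\gamma_t$ shrinks to a point. In
particular, every balanced figure-eight shrinks to a point.
\end{thma}

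The smooth convergence is due to Angenent \cite{An2}. What is new is that the limit arcs do not overlap. For two
disjoint arcs this is the strong maximum principle, but a crossing may travel back and forth along the arcs as
$t\to T$. Backward uniqueness is not available either: with no boundary condition, a nonzero solution of the heat
equation on an interval can vanish identically at a finite time. Proposition \ref{osc} shows that such a solution
has an unbounded number of sign changes, whereas the number of self-intersections is bounded.

For $n\geq2$ define
$$
\mathcal B_n=\{|x|\leq1,\ y=\pm x^{n-1}\}\cup\{|x|=1,\ |y|\leq1\}.
$$
The set $\mathcal B_2$ is the bowtie, and the others are the squeezed bowties.

\begin{thmb}
Assume one of the following.
\begin{itemize}
\item[(i)] $\gamma_0$ is a balanced figure-eight. In this case set $n=2$.
\item[(ii)] For some $n\geq2$, $\gamma_t$ is an $n$-loop for all $t<T$ and shrinks to a point.
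\end{itemize}
Place the limit point at the origin. There are positive functions $X(t),Y(t)$ and rotations $R_t$, which converge
as $t\to T$ and equal the identity in case (ii), such that
$$
\begin{pmatrix}X(t)^{-1}&0\\0&Y(t)^{-1}\end{pmatrix}R_t\,\gamma_t\longrightarrow\mathcal B_n
$$
in the Hausdorff distance. Moreover,
$$
\frac{Y}{X}\to0,\qquad \frac{XY}{T-t}\to\frac{n\pi}{2},\qquad X=(T-t)^{1/n+o(1)}.
$$
\end{thmb}

\begin{rmk}
The symmetry in (ii) belongs to the definition of an $n$-loop. Case (i) assumes nothing beyond the equality of the
areas. We do not determine the factor $(T-t)^{o(1)}$.
\end{rmk}

Here is the plan for Theorem B. The tangent flow is a double line, and the curve eventually consists of two
branches joined at two {\em tips}. The tips are much farther than $\sqrt{T-t}$ from the origin, so the tangent flow
does not see them. The width $w$ of the curve solves \eqref{diff}, which degenerates at the tips.

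We therefore pass to a primitive $Z$ of $w$, built from the Liouville form. It obeys a maximum principle up to the
tips, and at each tip $|Z|=\pi(T-t)$ exactly. The first fact shows that a single crossing forces the branches of a
figure-eight to be asymptotically straight. The second fact locates the tips.

\section{Proof of Theorem A}\label{A}

The domain of each branch decreases to a closed interval, possibly a point. Let $E_x$ be the finite set of
endpoints of these intervals, and let $x_0\notin E_x$. For a small interval $J$ around $x_0$, each branch either is
defined over $J$ for all $t$ close to $T$, or eventually misses $J$. The branches are bounded, so those of the first
kind extend smoothly to $t=T$ over $J$. Define $E_y$ in the same way, exchanging the coordinates. We obtain smooth
convergence outside the finite set $E_x\times E_y$.

Suppose that two branches agree at time $T$ on an interval around some $x_0\notin E_x$. By \eqref{diff}, all
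derivatives of their difference $w$ vanish there at time $T$. Hence $w=O((T-t)^k)$ near $x_0$ for every $k$. In the
variables $(\xi,\tau)$, the function $w$ solves \eqref{diff2} on $|\xi|\leq1$ and decays faster than every
exponential in $\tau$. The coefficient $a$ is bounded below and has bounded derivatives. The zeros of
$w(\cdot,\tau)$ are self-intersections of the curve, so their number is finite and uniformly bounded. This
contradicts Proposition \ref{osc}. The same argument applies to branches over the $y$-axis.

Now suppose that $\gamma_t$ does not shrink to a point. The convex hulls of the curves are nested, so in suitable
coordinates their projections to the $x$-axis all contain a fixed interval. This interval has a subinterval over
which there are at least two branches, all smooth up to time $T$. By the previous paragraph, their limits are
pairwise disjoint over some smaller interval. The winding number between the two highest ones is $\pm1$, and the
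area between them does not tend to zero. This proves the second assertion. The statement about figure-eights
follows, because the areas of both lobes tend to zero. \qed

\section{Tangent Flows}\label{tangent}

From now on we assume the hypotheses of Theorem B. We shift time so that $T=0$, and $\gamma_t$ shrinks to the
origin. The area enclosed by $\gamma_t$ is $O(|t|)$.

\begin{prop}\label{two}
After a fixed rotation in case (i), the following holds for $t$ close to $0$. The curve $\gamma_t$ has exactly two
branches $u_1,u_2$, defined on $I(t)=[X_-(t),X_+(t)]$. As $t\to0$,
$$
\frac{X_\pm(t)}{\sqrt{-t}}\to\pm\infty,\qquad
\frac{u_j(\sqrt{-t}\,\xi,t)}{\sqrt{-t}}\to0\quad\mbox{in }C^\infty_{loc}(\R).
$$
\end{prop}

We start with two lemmas.

\begin{lemm}\label{lines}
At good times the limit is a union of lines through the origin, each traced equally often in its two directions.
\end{lemm}

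\begin{proof}
If some limit curve is bounded, the length bounds force the whole of $M_\tau$ to converge in $C^1$ to a closed,
strictly locally convex curve. The rotation number is $0$ or $\pm1$, so this limit is convex and embedded. Then
$M_\tau$ is embedded, which is false. So the limit consists of lines.

The sectors between these lines have infinite area, while the area enclosed by $M_\tau$ is bounded. The winding
number of $M_\tau$ is therefore eventually zero on each compact subset of each open sector. It has no jump across
any of the lines, and this is the second assertion.
\end{proof}

\begin{lemm}\label{sheets}
Suppose that every tangent measure is the $x$-axis with multiplicity $m$.
\begin{itemize}
\item[(a)] There are $m$ branches of $M_\tau$ whose domains exhaust $\R$ and which converge to zero in
$C^\infty_{loc}$. For each $\Lambda$ they contain $M_\tau\cap B_\Lambda$ when $\tau$ is large.
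\item[(b)] Any two of them meet over $[-3,3]$ at arbitrarily large times.
\end{itemize}
\end{lemm}

\begin{proof}
Given $\tau_i\to\infty$, choose good times $\tau_i^-\in[\tau_i-2,\tau_i-1]$ and
$\tau_i^+\in[\tau_i+1,\tau_i+2]$. At $\tau_i^+$, there are $m$ branches converging to the axis in $C^1_{loc}$.
Before rescaling, their domains were larger at earlier times. So these domains exhaust $\R$ throughout
$[\tau_i^-,\tau_i^+]$.

At $\tau_i^-$ the curve is close to the axis on large balls. Comparison with large circles shows that, for any
$\varepsilon$ and $\Lambda$, it avoids $\{|x|\leq\Lambda,\ \varepsilon\leq|y|\leq1\}$ throughout
$[\tau_i^-,\tau_i^+]$ when $i$ is large. By continuity in time, the $m$ branches satisfy $|y|<\varepsilon$ there.
The interior estimates give smooth convergence at $\tau_i$. Any other part of $M_{\tau_i}$ meeting $B_\Lambda$
would add length at least $1$ in $B_{\Lambda+1}$, contrary to the convergence of the measures. By continuity, the
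$m$ branches are the same for all large $\tau$. This proves (a).

If (b) fails, the difference $g$ of two branches of $M_\tau$ is positive on $[-3,3]$ for large $\tau$. It solves
$$
g_\tau=ag_{\xi\xi}+(a_\xi-\xi/2)g_\xi+g/2,\qquad a\to1,\quad a_\xi\to0.
$$
The function $\phi=9-\xi^2$ satisfies $\phi''-\xi\phi'/2+\phi/2=(5+\xi^2)/2$, so it is a subsolution for large
$\tau$. Hence $g\geq\kappa\phi$ from some time on, with $\kappa>0$. This contradicts $g\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{two} in case (i)]
Two distinct lines in Lemma \ref{lines} would produce at least four self-intersections. So each tangent measure is
a single line of even multiplicity $m$.

We argue as in \cite[Theorem A]{Ne} to see that the line is unique. The angle $\theta$ is bounded, by the maximum
principle. For convex $f\geq0$ the integral $\int f(\theta)\Phi_{0,0}$ is monotone, so it has a limit. At good
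times this limit is $\sum_{j=1}^mf(\bar\theta_j)$, where $\bar\theta_j$ are the limit angles of the $m$ arcs. Since
$f$ is arbitrary, these angles do not depend on the sequence. Rotate the line to the $x$-axis, so that
$\bar\theta_j\in\pi\Z$, and apply Lemma \ref{sheets}.

The two values of $\theta$ at the double point differ by $\pi+\alpha\in(\pi,2\pi)$. By Lemma \ref{sheets}(b), any
two of the $\bar\theta_j$ must therefore differ by $\pi$ or $2\pi$. Hence $m\leq3$, and so $m=2$. The two arcs have
opposite directions, so we may assume that their limit angles are $0$ and $\pi$. We call them the {\em central
arcs}.

It remains to show that there are no other branches. For $t$ close to $0$, the finitely many critical values of
$\theta$ are monotone in time and have limits. Choose $c\in(0,\pi)$ so that $c+\pi\Z$ contains none of these
limits, and let $c'\in c+\pi\Z$. The components of $\{\theta\neq c'\}$ move continuously for $t$ close to $0$. On
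each of them $\max|\theta-c'|\geq\delta$, for a fixed $\delta>0$.

Let $f$ equal $|\theta-c'|$ on one component and zero elsewhere. It is a bounded subsolution. Apply \eqref{mean} at
its maximum point and let $t\to0$. The curve shrinks to the origin, so we get
$$
\delta\leq\int_{\gamma_{t'}}f\,\Phi_{0,0}\quad\mbox{for all $t'$ close to }0.
$$
The component thus meets $B_{\Lambda\sqrt{-t'}}$ for a fixed $\Lambda$, and it contains one of the central arcs.
It follows that $\theta$ takes the value $c$ exactly twice, and takes no other value in $c+\pi\Z$. Each line making
angle $c$ with the $x$-axis therefore meets $\gamma_t$ at most twice.

Use this for two values $c_1<\pi/2<c_2$. The corresponding lines through the origin meet the curve only on the
central arcs. The rest of the curve stays in the two sectors, bounded by these lines, that contain the $x$-axis. So
$\gamma_t$ meets the $y$-axis exactly twice. The domain of every branch shrinks strictly to $\{0\}$, so every branch
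crosses the $y$-axis. There are exactly two branches.
\end{proof}

\begin{proof}[Proof of Proposition \ref{two} in case (ii)]
A vertical line meets $\gamma_t$ at most twice. By Lemma \ref{lines} and the symmetry, a tangent measure is either
the $x$-axis with multiplicity two or a multiple of the $y$-axis. The set of tangent measures is connected, so the
same alternative holds for all of them. In the first case Lemma \ref{sheets} finishes the proof.

In the second case, apply Lemma \ref{sheets} with the coordinates exchanged. Both tips of $M_\tau$ tend to the
origin. Otherwise, along a sequence of times, the rescaled function $|u|$ would tend to infinity on a fixed interval,
against the area bound. The tips therefore lie on two different arcs $x=g_\pm(y)$, $|y|\leq4$. For $y\geq0$, the
function $g_-$ is the inverse of $|u|$ on an initial interval where $|u|$ increases. Likewise $g_+$ is its inverse
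on a final interval where $|u|$ decreases. These intervals cannot overlap, so $g_-<g_+$ on $[-3,3]$. This
contradicts Lemma \ref{sheets}(b).
\end{proof}

\section{Evolution Equations}\label{evol}

After a parabolic rescaling, assume that $\gamma_t$ has two branches for all $t\in[-1,0)$. Label them so that
$w=u_1-u_2$ is positive near $X_+$, and define
$$
Z(x,t)=-\pi t-\int_x^{X_+(t)}w(x',t)\,dx',\qquad x\in I(t).
$$
This is the form that Neves' function $\beta+2t\theta$ takes here. Indeed, let $\beta$ be a primitive of the
Liouville form $x\,dy-y\,dx$ along the arc through the right tip, with values $\beta_1,\beta_2$ on the two branches.
Then $-2Z=\beta_1-\beta_2+2\pi t-xw$, and $\pi$ is the limit of the difference of the angles. The equation for $Z$
below is the two-point version of $\partial_t\beta=\Delta\beta-2\theta$ \cite[Section 6]{Ne}.

\begin{prop}\label{Z}
In the interior of $I(t)$ we have
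$$
Z_x=w,\qquad Z_t=aZ_{xx},\qquad 0<a\leq1.
$$
At both tips, $Z_x=0$ and $|Z|=\pi|t|$.
\end{prop}

\begin{proof}
The integral in the definition of $Z$ is the signed area to the right of $x$. It decreases at a rate equal to the
total turning of the arc that bounds it, which is
$$
\pi+\arctan u_{1,x}-\arctan u_{2,x}.
$$
By \eqref{diff}, $Z_t=aw_x$. Clearly $w=0$ at the tips and $Z(X_+,t)=\pi|t|$. The signed area of the whole curve
tends to zero, and it decreases at the constant rate $0$ or $2\pi$. So it equals $0$ or $2\pi|t|$, and
$Z(X_-,t)=\pm\pi|t|$.
\end{proof}

\begin{lemm}\label{barrier}
Let $B=\kappa_0+\kappa\cosh(\lambda(x-x_0))e^{\lambda^2t}$, with $\kappa,\lambda>0$, and let $\ell$ be an affine
function of $x$.
\begin{itemize}
\item[(a)] If $|u_j-\ell|\leq B$ on $I(t_1)$ for both $j$, the same holds at all later times.
\item[(b)] If $|u_j-\ell|\leq B$ on the parabolic boundary of a rectangle contained in the domain of $u_j$, the
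same holds in the rectangle.
\item[(c)] If $x_0=0$ and $|Z|\leq B$ on $I(t_1)$, the same holds at all later times.
\end{itemize}
\end{lemm}

\begin{proof}
We have $B_t\geq bB_{xx}$ for every $b\in[0,1]$. Hence $B$ is a supersolution on the closed curve $\gamma_t$, on
which $y-\ell$ is caloric. This gives (a). Part (b) follows in the same way from \eqref{graph}.

For (c), the functions $B\pm Z$ are supersolutions in the interior of the shrinking interval $I(t)$. Their
$x$-derivative is positive at $X_+>0$ and negative at $X_-<0$, because $Z_x$ vanishes there. So their minimum is
never attained at a tip, and the maximum principle applies.
\end{proof}

\section{Proof of Theorem B}\label{B}

For $r>0$ set
$$
P_r=\{(x,t):\ |x|\leq r,\ \max(-1,-r^2)\leq t<0,\ x\in I(t)\},
$$
$$
S(r)=\min_{c\in\R}\ \max_{j}\ \sup_{P_r}|u_j-cx|,
$$
and let $c(r)$ be a minimizer. In case (ii) we take $c(r)=0$. The function $S$ is positive, bounded, and
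nondecreasing, and $|w|\leq2S(r)$ on $P_r$. Note that $P_r$ includes the tips once they satisfy $|x|\leq r$.

We record three estimates. First,
\begin{equation}\label{small}
S(r)=o(r),\qquad c(r)\to0\qquad\mbox{as }r\to0.
\end{equation}
Indeed, by Proposition \ref{two} and comparison with large circles placed at time $-r^2$, the curve avoids
$\{|x|\leq r,\ \varepsilon r\leq|y|\leq r\}$ for $-r^2\leq t<0$ when $r$ is small. Since $P_r$ is connected,
$|u_j|\leq\varepsilon r$ on it, and \eqref{small} follows.

Second, by Propositions \ref{two} and \ref{osc} applied to \eqref{diff2},
\begin{equation}\label{finite}
\sup_{|x|\leq\sqrt{-t}}|w(x,t)|\ \mbox{ is not }O(|t|^k)\mbox{ for some }k.
\end{equation}

Third, the interior estimates for \eqref{diff} give $|w_x(0,t)|\leq CS(2\sqrt{-t})/\sqrt{-t}$. We have
$|Z_t|\leq|w_x|$, and $Z(0,t)\to0$ as $t\to0$. Integrating in time,
\begin{equation}\label{center}
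|Z(0,t)|\leq C\sqrt{-t}\;S(2\sqrt{-t}).
\end{equation}

Given $r_i\to0$, define
$$
v^i_j(x,t)=\frac{u_j(r_ix,r_i^2t)-c(r_i)r_ix}{S(r_i)},\qquad x\in I^i(t)=r_i^{-1}I(r_i^2t).
$$
For a pair $v=(v_1,v_2)$ of polynomials, let $S_v(K)$ be defined like $S(K)$, with $P_K$ replaced by
$[-K,K]\times[-K^2,0]$.

\begin{lemm}\label{compact}
Suppose that $\gamma>1$ and $S(Kr_i)\leq CK^\gamma S(r_i)$ for all $K\geq1$. After passing to a subsequence,
$v^i_j$ converges locally smoothly on $\R\times(-\infty,0)$ to a polynomial solution $v_j$ of the heat equation, of
parabolic degree at most $\gamma$. Moreover, $S(Kr_i)/S(r_i)\to S_v(K)$ for every $K>0$.

If $t_i\to0$, $x_i\to x_0$, and $x_i\in I^i(t_i)$, then the following hold.
\begin{itemize}
\item[(a)] For all $c\in\R$, $\ \limsup|v^i_j(x_i,t_i)-cx_i|\leq\max_l|v_l(x_0,0)-cx_0|$.
\item[(b)] If the intervals $I^i(t_i)$ contain a fixed neighborhood of $x_0$, then $v^i_j(x_i,t_i)\to v_j(x_0,0)$.
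\end{itemize}
\end{lemm}

\begin{proof}
Evaluating at $(r,-r^2)$ shows that
\begin{equation}\label{slopes}
|c(R)-c(r)|\leq2S(R)/r\quad\mbox{for $r$ small and }R\geq r.
\end{equation}
Hence $|v^i_j|\leq CK^{\gamma+1}$ on the rescaled set $P_{Kr_i}$, for all $K\geq1$. By \eqref{graph} and
Proposition \ref{two}, $v^i_j$ solves $v_t=b\,v_{xx}$ with $b\to1$ locally smoothly on $\{t<0\}$. So a subsequence
converges to a solution of the heat equation with polynomial growth, that is, to a polynomial.

To prove (a), let $M$ be its right hand side and let $\varepsilon>0$. For $\lambda$ large, and then
$\delta\leq\lambda^{-2}$ small, we have
$$
|v^i_j(x,-\delta)-cx|\leq M+\varepsilon+\varepsilon\cosh(\lambda(x-x_0))
$$
on all of $I^i(-\delta)$ when $i$ is large. This uses the convergence on bounded intervals and the growth bound
outside them. By Lemma \ref{barrier}(a), the left hand side of (a) is at most $M+\varepsilon+e\varepsilon$.

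The proof of (b) is the same, with Lemma \ref{barrier}(b) applied to $v^i_j-v_j(x_0,0)$ on
$[x_0-\eta,x_0+\eta]\times[-\delta,t_i]$. This rectangle lies in the domain because the intervals $I(t)$ are
nested. On its lateral sides $v^i_j$ is bounded independently of $\delta$, so the barrier dominates there when
$\lambda$ is large.

Local convergence and \eqref{slopes} give $\liminf S(Kr_i)/S(r_i)\geq S_v(K)$. The opposite inequality follows from
local convergence and (a). In particular $S_v(K)\leq CK^\gamma$ for $K\geq1$, which bounds the degree.
\end{proof}

By \eqref{finite}, there is a least integer $d\geq1$ with $\limsup_{r\to0}S(r)/r^{d+1/2}=\infty$. By minimality, or
by \eqref{small} if $d=1$,
\begin{equation}\label{upper}
S(r)=O(r^{d-1/2}).
\end{equation}

\begin{lemm}\label{homog}
Every sequence $r_i\to0$ satisfies the hypothesis of Lemma \ref{compact}, with $\gamma=d+1/2$. In every limit,
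$v_1$ and $v_2$ are multiples of $h_d$.
\end{lemm}

\begin{proof}
Consider pairs $v$ of polynomial solutions of degree at most $d$, modulo multiples of $(x,x)$. Let $v^{(l)}$ be the
part of degree $l$. By scaling and the equivalence of norms, there is $A=A(d)$ such that
$$
A^{-1}m_v(K)\leq S_v(K)\leq Am_v(K),\qquad m_v(K)=\max_l|v^{(l)}|K^l.
$$
Fix $\lambda\in(0,1)$ with $A^2\lambda^{1/4}<1$, and put $q_k=S(\lambda^{k+1})/S(\lambda^k)$.

Call $k$ a {\em record} if $S(\lambda^l)/\lambda^{l\gamma}\leq S(\lambda^k)/\lambda^{k\gamma}$ for all
$0\leq l\leq k$. There are infinitely many records, by the choice of $d$. Lemma \ref{compact} applies along any
sequence of them. The limit has $S_v(1)=1$ and degree at most $d$, so
$S_v(\lambda)\geq A^{-2}\lambda^d>\lambda^\gamma$. Thus $q_k>\lambda^\gamma$ for every large record $k$, and then
$k+1$ is also a record. All large $k$ are therefore records, which proves the first assertion.

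Suppose that a limit $v$ has $S_v(\lambda)\geq\lambda^{d-1/4}$. Then $m_v(\lambda)>\lambda^dm_v(1)$, so the maximum
defining $m_v(\lambda)$ is attained at some $l\leq d-1$. Hence
$$
S_v(\lambda^2)\geq A^{-2}\lambda^{d-1}S_v(\lambda)>\lambda^{d-3/4}S_v(\lambda).
$$
By compactness, for large $k$ the inequality $q_k\geq\lambda^{d-1/4}$ implies $q_{k+1}\geq\lambda^{d-3/4}$. It
would then persist and give $S(r)\geq c\,r^{d-3/4}$ with $c>0$, contrary to \eqref{upper}. So
$q_k<\lambda^{d-1/4}$ for all large $k$. Every limit thus has $S_v(K)\leq CK^{d-1/4}$ for $K\leq1$, and no part of
degree less than $d$ modulo $(x,x)$.

It remains to consider multiples of $(x,x)$. Since $|v^i_j|\leq1$ on the rescaled $P_{r_i}$ and $S_v(1)=1$, the
value $c=0$ is a minimizer in $S_v(1)$. If $d=1$ there is nothing more to prove. In case (ii) we have $v_1=-v_2$,
which excludes such a term. In case (i) we show next, using only \eqref{upper}, that $d=1$.
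\end{proof}

\begin{lemm}\label{one}
In case (i), $d=1$.
\end{lemm}

\begin{proof}
Suppose that $d\geq2$, and let $N(r)=\sup_{P_r}|Z|$. By \eqref{upper}, \eqref{center}, and $Z_x=w$, we have
$N(r)=O(r^{5/2})$. By \eqref{finite} and the interior estimates for $Z$, there are $\gamma>3$ and $\rho_i\to0$ with
$N(\rho_i)/\rho_i^\gamma\to\infty$. Put
$$
\psi_i(r)=r^{9/4}\max(1,r/\rho_i)^{\gamma-9/4},
$$
and choose $r_i$ at which $N/\psi_i$ is at least half of its supremum. If $r_i$ stayed away from zero, comparison
with $r=\rho_i$ would give $N(\rho_i)\leq C\rho_i^\gamma$. So $r_i\to0$. By the choice of $r_i$,
$$
N(Kr_i)\leq2\max(K^{9/4},K^\gamma)\,N(r_i)\quad\mbox{for all }K>0.
$$

By Propositions \ref{two} and \ref{Z}, a subsequence of $Z^i=Z(r_ix,r_i^2t)/N(r_i)$ converges locally smoothly on
$\{t<0\}$. The limit $Z^\infty$ is a polynomial solution of the heat equation with no terms of degree at most two.

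We claim that $Z^\infty\neq0$. Otherwise, for any $\varepsilon>0$, we would have
$|Z^i(x,-1)|\leq\varepsilon\cosh x$ on $I^i(-1)$ for large $i$. Lemma \ref{barrier}(c) would then give
$|Z^i|\leq e\,\varepsilon\cosh1$ on the whole rescaled $P_{r_i}$, where the supremum of $|Z^i|$ is $1$.

The lowest order term of $Z^\infty$ is therefore a nonzero multiple of $h_k$, with $k\geq3$. Consequently
$Z^\infty_x(\cdot,t)$ changes sign at least twice for $t<0$ close to $0$. So $w=Z_x$ has two interior zeros at some
time. This is impossible for a figure-eight.
\end{proof}

We can now finish the proof. In every limit,
\begin{equation}\label{limit}
v_1=-v_2=\pm\sigma h_d,\qquad \sigma^{-1}=\sup_{[-1,1]\times[-1,0]}|h_d|.
\end{equation}
In case (ii) this follows from the symmetry. In case (i) it follows from $d=1$ and the fact that $c=0$ is a
minimizer in $S_v(1)$. In particular $S(2r)/S(r)\to2^d$, so $S(r)=r^{d+o(1)}$. Define
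$$
X(t)=\max(X_+(t),-X_-(t)),\qquad Y(t)=\sigma S(X(t)).
$$

Take any sequence $t_i\to0$, and apply Lemmas \ref{compact} and \ref{homog} with $r_i=X(t_i)$. The rescaled times
$s_i=t_i/r_i^2$ tend to zero, by Proposition \ref{two}. After passing to a subsequence, $I^i(s_i)$ converges to an
interval $[x_-,x_+]$ with $x_-\leq0\leq x_+$ and $\max(x_+,-x_-)=1$. The functions $v^i_j(\cdot,s_i)$ are bounded.
By Lemma \ref{compact}(b), they converge to $v_j(\cdot,0)$ locally uniformly on $(x_-,x_+)$.

We locate the tips using $Z$. By \eqref{center}, $Z(0,t_i)=o(r_iS(r_i))$. Integrate $Z_x=w$ from $0$ to either tip,
where $|Z|=\pi|t_i|$. Together with \eqref{limit}, this gives
$$
\lim_{i\to\infty}\frac{\pi|t_i|}{X(t_i)Y(t_i)}=\frac{2|x_+|^{d+1}}{d+1}=\frac{2|x_-|^{d+1}}{d+1}.
$$
Hence $x_\pm=\pm1$. As the sequence was arbitrary,
\begin{equation}\label{area}
\frac{X_\pm}{X}\to\pm1,\qquad\frac{XY}{|t|}\to\frac{(d+1)\pi}{2}.
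\end{equation}

Consider the image of $\gamma_{t_i}$ under the map
\begin{equation}\label{shear}
(x,y)\longmapsto\left(\frac xX,\ \frac{y-c(X)x}{Y}\right).
\end{equation}
Over compact subsets of $(-1,1)$ it converges uniformly to the graphs $y=\pm x^d$. By Lemma \ref{compact}(a), its
limit points over $x=\pm1$ satisfy $|y|\leq1$. The arc through each tip joins the two graphs, so it accumulates on
the whole vertical segment. The images therefore converge to $\mathcal B_{d+1}$. By \eqref{small}, $c(X)\to0$ and
$Y/X\to0$. So the limit is unchanged if the shear in \eqref{shear} is replaced by the rotation through the angle
$-\arctan c(X)$. From \eqref{area} and $S(r)=r^{d+o(1)}$ we also get $X=|t|^{1/(d+1)+o(1)}$.

It only remains to show that $d=n-1$ in case (ii). Apply \eqref{limit} at the scale $\sqrt{-t}$. For each large
$\Lambda$ and for $t$ close to $0$, the function $w(\cdot,t)$ has exactly $d$ zeros in $|x|\leq\Lambda\sqrt{-t}$.
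If $n-1>d$, there are self-intersections at points $x_i$ and times $t_i\to0$ with $|x_i|/\sqrt{-t_i}\to\infty$.
Take $r_i=|x_i|$. Since $(v_1-v_2)(\pm1,0)\neq0$, Lemma \ref{compact}(b) and \eqref{area} force $|x_i|/X(t_i)\to1$.

The outermost loop on that side then has area $o(XY)=o(|t_i|)$. But this loop persists until time $0$ and loses area
at a rate at least $\pi$, so its area is at least $\pi|t_i|$. This contradiction completes the proof. \qed

\appendix

\section{}

The next proposition says that a solution of a parabolic equation in one space variable can decay very fast only by
oscillating. No boundary condition is imposed.

\begin{prop}\label{osc}
Let $w$ be a smooth solution, not identically zero, of
$$
w_\tau=aw_{\xi\xi}+bw_\xi\quad\mbox{on }[-1,1]\times[0,\infty).
$$
Assume that $b$ is bounded, and that $a$ is Lipschitz and lies between two positive constants. If
$\sup_\xi|w(\xi,\tau)|=O(e^{-k\tau})$ for every $k$, then the number of sign changes of $w(\cdot,\tau)$ is
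unbounded.
\end{prop}

\begin{proof}
For $p\geq1$ let
$$
\Psi=p\log(1-\xi^2)+p^2(\tau+\log\tau).
$$
By the decay assumption, $|w|e^{\Psi}$ attains a positive maximum at a point $(\xi_p,\tau_p)$ with $|\xi_p|<1$ and
$\tau_p>0$. Define $\lambda>0$ by
$$
\lambda^2=(\Psi_\xi^2+\Psi_\tau)(\xi_p,\tau_p)=\frac{4p^2\xi_p^2}{(1-\xi_p^2)^2}+p^2+\frac{p^2}{\tau_p}.
$$
Then $\lambda(1-\xi_p^2)\geq p$ and $\lambda^2\tau_p\geq p^2$.

Use the variables $z=\lambda(\xi-\xi_p)$ and $s=\lambda^2(\tau-\tau_p)$. The two inequalities show that the domain
exhausts $\R^2$ as $p\to\infty$. They also show that $\Psi_{zz}=O(1/p)$ and $\Psi_{ss}=O(1/p^2)$ on compact sets.
So, along a subsequence, $\Psi-\Psi(\xi_p,\tau_p)$ converges locally uniformly to $\mu z+\nu s$, where $\nu\geq0$
and $\mu^2+\nu=1$.

In these variables the functions $w/w(\xi_p,\tau_p)$ are locally uniformly bounded, by the maximum property. Their
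second order coefficients converge to a constant $a_0>0$ along a subsequence, and their first order coefficients tend
to zero. By the interior $L^q$ estimates, a further subsequence converges locally uniformly to a function $v$ on
$\R^2$ with
$$
v_s=a_0v_{zz},\qquad v(0,0)=1,\qquad |v|\leq e^{-\mu z-\nu s}.
$$
The function $g=e^{\mu z+\nu s}v$ is bounded on $\R^2$ and solves
$$
g_s=a_0(g_{zz}-2\mu g_z+\mu^2g)+\nu g.
$$
Its Fourier transform in $(z,s)$ is therefore supported at the two points $\pm(\kappa,-2a_0\mu\kappa)$, where
$\kappa^2=\mu^2+\nu/a_0>0$. Since $g$ is bounded and $g(0,0)=1$, we get
$$
g(z,0)=\cos\kappa z+C\sin\kappa z
$$
for some constant $C$. Thus $v(\cdot,0)$ changes sign infinitely often. The number of sign changes of
$w(\cdot,\tau_p)$ tends to infinity along the subsequence.
\end{proof}

\end{document}
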